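# Global convergence towards pulled fronts and existence of minimizing fronts for parabolic gradient systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** This article deals with systems $u_t=-\nabla V(u)+u_{xx}$ on the real line, with $u$ vector-valued and $V$ coercive. Oliver-Bonafoux and Risler proved that every critical point of $V$ other than a global minimum point is invaded by a pulled or pushed front. Their theorem is strengthened in two ways. First, the front can be chosen to minimize the energy, so that it has no unstable spectrum. Second, such fronts are shown to attract solutions globally. Suppose that the critical point is linearly unstable, that $V$ satisfies a Hölder condition there, and that no front lies exactly at the pulled-to-pushed transition. Then every steep initial condition outside a closed nowhere dense set leads to invasion through pushed fronts, or through pulled fronts with Bramson's logarithmic delay. No smallness, order-preserving structure or spectral hypothesis is required. A weaker statement covers the transition case.

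## 1 Introduction

### 1.1 System

We study the system
$$u_t=-\nabla V(u)+u_{xx},\qquad x\in\mathbb R,\quad u(x,t)\in\mathbb R^d.\tag{1.1}$$
Throughout, $V$ belongs to $C^2(\mathbb R^d,\mathbb R)$ and satisfies
$$\liminf_{|u|\to\infty}\frac{u\cdot\nabla V(u)}{|u|^2}>0,\tag{H$_{\rm coerc}$}$$
$$V(0)=0,\qquad\nabla V(0)=0,\qquad\min V<0.\tag{H$_{\rm crit}$}$$
Some statements also require that, for some $\alpha\in(0,1]$,
$$\nabla V(u)=D^2V(0)u+O(|u|^{1+\alpha})\quad\text{as }u\to0.\tag{H$_\alpha$}$$

### 1.2 Travelling fronts and linearization at the invaded critical point

A *front* with speed $c>0$ is a bounded nonconstant solution $\phi:\mathbb R\to\mathbb R^d$ of
$$\phi''+c\phi'=\nabla V(\phi)\tag{1.2}$$
that tends to $0$ at $+\infty$.

Write $\mu_1\le\dots\le\mu_d$ for the eigenvalues of $D^2V(0)$, $N$ for the eigenspace of $\mu_1$, and $P$ for the orthogonal projection onto $N$. The linearization of (1.2) at $0$ has the eigenvalues $-c/2\pm\sqrt{c^2/4+\mu_j}$. The *linear spreading speed* is
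$$c_{\rm lin}=2\sqrt{\max(-\mu_1,0)}.$$

### 1.3 Pushed, pulled, and borderline fronts

By Perron's theorem [Ha, Chapter X], $\xi^{-1}\ln(|\phi(\xi)|+|\phi'(\xi)|)$ converges at $+\infty$ to the real part of one of these eigenvalues. The opposite of this limit is the *steepness* of the front.

**Definition 1.1 (types of fronts).** A front with speed $c$ is

- *pushed* if its steepness exceeds $c/2$;
- *pulled* if $c=c_{\rm lin}$ and its steepness is $c/2$;
- *borderline* if $c=c_{\rm lin}$ and $\phi(\xi)=O(e^{-c\xi/2})$ at $+\infty$.

For $a\in N\setminus\{0\}$, let $\mathcal F_a$ be the set of pulled fronts with *amplitude* $a$, meaning that $\xi^{-1}e^{c_{\rm lin}\xi/2}\phi(\xi)\to a$ at $+\infty$.

A borderline front is either a pushed front with speed exactly $c_{\rm lin}$ or a "pushmi-pullyu" pulled front. Both kinds are described as non-generic in [OR2, Sections 1.4 and 2]; this is not used below. Section 2.3 gives simple conditions that exclude them.

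### 1.4 Energy and minimizing fronts

Let $H^1_c$ be the space of functions $\phi$ such that $e^{c\xi/2}\phi$ and $e^{c\xi/2}\phi'$ are in $L^2(\mathbb R)$. For an interval $I$, set
$$\mathcal E_{c,I}[\phi]=\int_I e^{c\xi}\Big(\tfrac12|\phi'|^2+V(\phi)\Big)\,d\xi,\qquad \mathcal E_c=\mathcal E_{c,\mathbb R}.$$
The *maximal nonlinear invasion speed* $c_{\rm nl}$ is the supremum of the speeds $c$ for which $\mathcal E_c$ takes a negative value on $H^1_c$.

**Definition 1.2 (minimizing front).** A solution $\phi$ of (1.2) is *minimizing* if $\mathcal E_{c,I}[\phi+\psi]\ge\mathcal E_{c,I}[\phi]$ for every bounded interval $I$ and every $\psi\in H^1_0(I)$.

The second variation at a minimizing front is nonnegative. Hence the linearized operator $\partial_\xi^2+c\partial_\xi-D^2V(\phi)$, which is self-adjoint in $L^2(e^{c\xi}d\xi)$, has its spectrum in $(-\infty,0]$.

### 1.5 Main results

The first conclusion below has the same hypotheses as the main theorem of [OR2], and contains it.

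**Theorem 1 (existence of minimizing fronts).**

1. There exists a minimizing front with speed $c_{\rm nl}\ge c_{\rm lin}$ which is pulled or pushed.
2. If $\mu_1<0$, a minimizing front with speed $c$ exists if and only if $c\ge c_{\rm nl}$.
3. If $c_{\rm nl}=c_{\rm lin}$, (H$_\alpha$) holds and there is no borderline front, then $\mathcal F_a$ contains a minimizing front for every $a\in N\setminus\{0\}$.

The other results concern the dynamics of (1.1) when $\mu_1<0$. For $k>2$, let $\mathcal X_k$ be the Banach space of continuous functions $u_0:\mathbb R\to\mathbb R^d$ such that
$$\|u_0\|_{\mathcal X_k}=\sup_{x\in\mathbb R}\big(1+e^{c_{\rm lin}x/2}(1+x_+)^k\big)|u_0(x)|<\infty,$$
where $x_+=\max(x,0)$. Call $u_0\in\mathcal X_k$ *steep* if it decays faster than every exponential at $+\infty$. *Convergence on half-lines* means uniform convergence on $[-L,+\infty)$ for every $L$. Finally, set
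$$x_*(t)=c_{\rm lin}t-\frac3{c_{\rm lin}}\ln t.$$

**Theorem 2 (global behaviour at the leading edge).** *Assume $\mu_1<0$ and* (H$_\alpha$). *Let $k>2$, and let $u$ be the solution of (1.1) with initial condition $u_0\in\mathcal X_k$. One possibility is:*

- **(A)** *$\mathcal E_{c_{\rm lin}}[u(\cdot,t)]<0$ for some $t>0$. This requires $c_{\rm nl}>c_{\rm lin}$.*

*If (A) fails, exactly one of the following holds.*

- **(B)** *The family $u(x_*(t)+\cdot,t)$, $t\ge1$, is relatively compact for convergence on half-lines. There is $a\in N\setminus\{0\}$ such that its limit points as $t\to+\infty$ form a connected subset of $\mathcal F_a$.*
- **(C)** *There are times $t_n\to+\infty$ and points $x_n$, with $0\le x_n-x_*(t_n)=O(\ln t_n)$, such that $u(x_n+\cdot,t_n)$ converges on half-lines to a borderline front.*
- **(D)** *$u(x_*(t)+\cdot,t)\to0$ on half-lines as $t\to+\infty$.*

In case (B), the solution converges to a single pulled front whenever $\mathcal F_a$ is finite or countable.

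**Theorem 3 (case (D) is exceptional).** *Assume in addition that $k<5/2$. The set $\mathcal Z$ of initial conditions of type (D) is meagre in $\mathcal X_k$. If there is no borderline front, then $\mathcal Z$ is closed, and every element of $\mathcal Z$ can be moved out of $\mathcal Z$ by a smooth compactly supported perturbation of arbitrarily small $\mathcal X_k$-norm.*

For steep initial conditions, case (A) is treated in [OR1]. Combining the results gives the following statement.

**Corollary 1.3 (invasion through pushed or pulled fronts).** *Assume $\mu_1<0$ and* (H$_\alpha$), *and that there is no borderline front. Let $2<k<5/2$. The steep initial conditions contain a subset, open and dense for the $\mathcal X_k$-norm, on which one of the following holds:*

- *the solution invades $0$ through pushed fronts at a speed greater than $c_{\rm lin}$;*
- *it invades $0$ through pulled fronts located at $x_*(t)$, as in (B).*

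**Remarks.**

1. Case (D) cannot be removed, even among solutions that do invade $0$. Take $V=\sum_{j=1}^2(\mu_ju_j^2/2+u_j^4/4)$ with $\mu_1<\mu_2<0$. Let $u_1\equiv0$, and let $u_2(\cdot,0)$ be a nonnegative compactly supported bump. This solution spreads at the speed $2\sqrt{-\mu_2}<c_{\rm lin}$.
2. Case (C) occurs for scalar equations at the pulled-to-pushed transition, where the coefficient $3$ in $x_*$ becomes $1$ [Gi]. The condition $k>2$ is already needed for the Fisher–KPP equation [Br].
3. In case (C), convergence is proved only along a sequence of times. The behaviour far behind the leading edge is not addressed.

### 1.6 Principle of the proofs and bibliographical comments

The weighted energy goes back to Fife and McLeod [FM] and was developed by Muratov [Mu]. Fronts of finite energy were obtained by constrained minimization in [LMN, AK, CL]. Global convergence was derived from this energy for the invasion of a local minimum point [Ri, GJ], and for pushed invasion [OR1].

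Pulled fronts typically do not have finite energy. Oliver-Bonafoux and Risler [OR2] reached them through a perturbation of the potential. They left open whether a pulled front without unstable point spectrum exists, even for generic $V$ with $c_{\rm nl}=c_{\rm lin}$. Theorem 1 provides one as soon as there is no borderline front. They also conjectured that steep invading solutions approach pulled or pushed fronts travelling at a speed at least $c_{\rm lin}$. Corollary 1.3 proves this in the absence of borderline fronts, up to an exceptional set which Remark 1 shows to be unavoidable.

For scalar equations, convergence with the logarithmic delay is due to Bramson [Br]; see [HNRR, NRR, Gi] for proofs by comparison. Without a comparison principle, the closest results are those of Avery and Scheel [AS] and Avery [Av], surveyed in [AHS]. They are not limited to gradient systems, but they are local: the initial condition must be near a given front glued to a diffusive tail. They also assume a simple double root of the dispersion relation, a strictly stable wake, and the absence of unstable eigenvalues and resonances. Theorem 2 needs none of these assumptions. We know of no earlier global convergence result towards pulled fronts for general gradient systems.

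Theorem 1 is proved by minimizing on a half-line with a small boundary value in $N$. The steepness of the limit is controlled by an invariant cone, a device borrowed from [OR2].

For Theorem 2, the leading edge is compared with a solution of the Dirichlet heat equation, whose first moment fixes the amplitude. This idea comes from [EvS, HNRR, NRR]. The use of compactness at times of small dissipation follows [Ri, GJ, OR1]. The new ingredients are an energy measured relative to the diffusive tail, and a bootstrap. In the frame $x_*(t)$, a polynomial bound on the weighted solution controls its distance to the tail. That distance controls the relative energy, and the relative energy returns a polynomial bound with a smaller exponent. After finitely many steps the exponent is zero and the total dissipation is finite.

## 2 Preliminaries: energy in travelling frames and tails of fronts

### 2.1 Known results

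The following facts are Corollary 1.12, Proposition 2.6, Theorem 2 and Theorem 1 of [OR1].

**Proposition 2.1 (variational structure and pushed invasion).**

1. *One has $0<c_{\rm nl}<\infty$ and $c_{\rm lin}\le c_{\rm nl}$. Moreover, $\mathcal E_c\ge0$ on $H^1_c$ if and only if $c\ge c_{\rm nl}$.*
2. *If $c_{\rm nl}>c_{\rm lin}$, there is a pushed front with speed $c_{\rm nl}$.*
3. *Suppose that, at some positive time, a bounded solution $u$ belongs to every $H^1_c$ and has negative energy $\mathcal E_{c_0}$ for some $c_0>c_{\rm lin}$. Then $u$ invades $0$ through pushed fronts at a speed $c>c_0$. That is, for some function $\tilde x$ with $\tilde x'(t)\to c$, the profile $u(\tilde x(t)+\cdot,t)$ approaches on half-lines the set of pushed fronts with speed $c$.*

In particular, $c_{\rm nl}=c_{\rm lin}$ implies $\mu_1<0$.

### 2.2 Normalization and conjugated variables

Fix $R_V>0$ such that $u\cdot\nabla V(u)>0$ for $|u|\ge R_V$. Whenever $\mu_1<0$, we rescale $x$ and $t$ so that
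$$\mu_1=-1,\qquad c_{\rm lin}=2.$$
This shifts $x_*$ by a constant and multiplies amplitudes by a positive factor, so the statements are unaffected. Set
$$U(u)=V(u)+\tfrac12|u|^2,\qquad M=D^2U(0),\qquad g(u)=\nabla U(u)-Mu,$$
$$F(\xi,W)=e^\xi\nabla U(e^{-\xi}W)=MW+e^\xi g(e^{-\xi}W).$$
The matrix $M$ is symmetric and nonnegative, with kernel $N$. For $W=e^\xi\phi$, system (1.2) with $c=2$ reads $W''=F(\xi,W)$. For bounded $\phi\in H^1_2$,
$$\mathcal E_2[\phi]=\mathcal H[W]:=\int_{\mathbb R}\Big(\tfrac12|W'|^2+e^{2\xi}U(e^{-\xi}W)\Big)\,d\xi.$$

As long as $e^{-\xi}W$ stays in a fixed ball, $F$ is Lipschitz in $W$, uniformly in $\xi$. In the same range, (H$_\alpha$) gives
$$|e^\xi g(e^{-\xi}W)|\le Ce^{-\eta\xi}|W|^{1+\eta}\qquad\text{for }0<\eta\le\alpha,\tag{2.1}$$
$$\big|e^{2\xi}U(e^{-\xi}W)-\tfrac12W\cdot MW\big|\le Ce^{-\alpha\xi}|W|^{2+\alpha}.\tag{2.2}$$

### 2.3 Fronts travelling at the linear spreading speed

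In this subsection, $\mu_1=-1$ and (H$_\alpha$) holds.

**Lemma 2.2 (asymptotics of the tail).** *Let $\phi$ be a bounded solution of (1.2) on $\mathbb R$ with $c=2$. Suppose that $W=e^\xi\phi$ is $O(e^{\eta\xi})$ at $+\infty$ for every $\eta>0$. Then there are $a,b\in N$ such that $W-a\xi-b$ and $W'-a$ decay exponentially at $+\infty$. If $a\ne0$, then $\phi\in\mathcal F_a$. If $a=0$, then $\phi$ is zero or a borderline front.*

*Proof.* By (2.1), $W''=MW+O(e^{-\alpha\xi/2})$. For the component in $N$, integrate twice. For a component associated with an eigenvalue $\omega^2>0$ of $M$, variation of constants gives a multiple of $e^{\omega\xi}$, plus a term that decays exponentially together with its derivative. The growth assumption forces that multiple to vanish. ∎

**Remarks.**

1. *Excluding borderline fronts.* Solutions of $W''=F(\xi,W)$ satisfy
$$\Big(\tfrac12|W'|^2-W\cdot W'-e^{2\xi}U(\phi)\Big)'=-|W'|^2-2e^{2\xi}U(\phi).$$
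For a borderline front the bracket vanishes at both ends, so $\mathcal H[W]=0$. Therefore, under the KPP-type condition $V(u)\ge\frac12\mu_1|u|^2$, that is $U\ge0$, there is no borderline front and $c_{\rm nl}=c_{\rm lin}$.

   Likewise, if $c_{\rm nl}=c_{\rm lin}$ for $V$, then $V+\varepsilon|u|^4$ has no borderline front for any $\varepsilon>0$. Such a front would have $\mathcal H[W]<0$ for the potential $V$. Cutting $W$ off over $[L,2L]$, with $L$ large, would then contradict $\mathcal E_2\ge0$.

2. *The Ginzburg–Landau system.* The system $u_t=u_{xx}+u-|u|^2u$ satisfies the KPP-type condition, with $N=\mathbb R^d$. Along a front, $e^{2\xi}\phi\wedge\phi'$ is constant and vanishes at $-\infty$, so $\phi$ stays on a line through $0$. Let $f_*$ be the critical front of the scalar equation, normalized by $f_*(\xi)\sim\xi e^{-\xi}$. For $2<k<5/2$ and $u_0$ in an open dense subset of $\mathcal X_k$, Theorems 2 and 3 give $a\neq0$ such that
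$$u\big(2t-\tfrac32\ln t+\xi,t\big)\to\frac a{|a|}\,f_*(\xi-\ln|a|)\quad\text{on half-lines.}$$
For $d\ge2$ this system is outside the hypotheses of [Av].

## 3 Proof of Theorem 1

### 3.1 Pushed case and lower bound on the speed

Suppose that $c_{\rm nl}>c_{\rm lin}$, and let $\phi$ be a pushed front with speed $c=c_{\rm nl}$. It belongs to $H^1_c$, and
$$\Big(e^{c\xi}\big(\tfrac12|\phi'|^2-V(\phi)\big)\Big)'=-c\,e^{c\xi}\big(\tfrac12|\phi'|^2+V(\phi)\big).$$
Thus $\mathcal E_c[\phi]=0=\inf\mathcal E_c$, and conclusion 1 holds in this case.

Next, let $\phi$ be any minimizing front, with speed $c$. The minimizing property is preserved by translations and by $C^1_{\rm loc}$ limits, so the zero solution is minimizing. Hence $\mathcal E_c\ge0$ on compactly supported functions. By cutting off, the same holds on bounded elements of $H^1_c$. Radial projection onto the ball of radius $R_V$ does not increase the energy, so $\mathcal E_c\ge0$ on $H^1_c$. Therefore $c\ge c_{\rm nl}$.

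It remains to construct fronts when $\mu_1=-1$ and $c\ge c_{\rm nl}$. This is assumed for the rest of the section.

### 3.2 Minimizers on a half-line

Fix a unit vector $\mathfrak u\in N$. For small $\varepsilon>0$, minimize $\mathcal E_{c,(-\infty,0]}$ under the condition $\phi(0)=\varepsilon\mathfrak u$. By radial projection, it is enough to consider functions bounded by $R_V$. The direct method then gives a minimizer $\phi_\varepsilon$ with $|\phi_\varepsilon|\le R_V$. It solves (1.2), so $\phi_\varepsilon'$ and $\phi_\varepsilon''$ are bounded uniformly in $\varepsilon$.

**Lemma 3.1 (flatness near the boundary).** *As $\varepsilon\to0$, $\phi_\varepsilon\to0$ locally uniformly on $(-\infty,0]$.*

*Proof.* Comparison with a constant function bounds the energy of $\phi_\varepsilon$ by $V(\varepsilon\mathfrak u)/c$. Any limit $\phi_0$ therefore has nonpositive energy, and $\phi_0(0)=0$. Its extension by zero minimizes $\mathcal E_c$ over $H^1_c$, because $c\ge c_{\rm nl}$. This extension solves (1.2) on $\mathbb R$ and vanishes on a half-line, so it is zero. ∎

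### 3.3 Backward invariant cone

Let $\lambda=c/2-\sqrt{c^2/4-1}>0$. Let $\mathcal A$ be the matrix of the linearization of (1.2) at $0$, in the variable $\Psi=(\phi,\phi')$. Split $\mathbb R^{2d}=E_-\oplus E_+$ according to whether the eigenvalues of $\mathcal A$ are at most $-\lambda$ or greater than $-\lambda$.

The space $E_+$ is spanned by eigenvectors for the eigenvalues $-c/2+\sqrt{c^2/4+\mu_j}$ with $\mu_j>\mu_1$. Their first components form a basis of $N^\perp$. Hence $E_+\cap(N\times\mathbb R^d)=\{0\}$.

Choose $\eta\in(0,\lambda/2)$ so small that the eigenvalues on $E_+$ are at least $-\lambda+4\eta$. If (H$_\alpha$) holds, require also $\eta\le\alpha/8$. There are Euclidean norms on $E_\pm$ such that
$$\langle\mathcal A\Psi,\Psi\rangle\le(-\lambda+\eta)|\Psi|^2\ \text{ on }E_-,\qquad\langle\mathcal A\Psi,\Psi\rangle\ge(-\lambda+4\eta)|\Psi|^2\ \text{ on }E_+.$$
After multiplying the first norm by a large constant,
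$$N\times\mathbb R^d\subset\mathcal C:=\{\Psi:|\Psi_+|\le|\Psi_-|\}.$$

Since $V$ is $C^2$, there is $r>0$ such that, for $|\phi|\le r$, both components of the nonlinear remainder have norm at most $\frac\eta2(|\Psi_-|+|\Psi_+|)$. A nonzero solution with $|\phi|\le r$ thus satisfies
$$|\Psi_-|'\le(-\lambda+2\eta)|\Psi_-|\ \text{ in }\mathcal C,\qquad|\Psi_+|'\ge(-\lambda+3\eta)|\Psi_+|\ \text{ on }\partial\mathcal C.\tag{3.1}$$
In particular, it cannot leave $\mathcal C$ as $\xi$ decreases.

### 3.4 Passing to the limit

For $\varepsilon<r$, the solution $\Psi_\varepsilon=(\phi_\varepsilon,\phi_\varepsilon')$ lies in $\mathcal C\setminus\{0\}$ at $\xi=0$. By (3.1), it grows exponentially as $\xi$ decreases, as long as $|\phi_\varepsilon|\le r$. Since it is bounded, there is a smallest $L_\varepsilon>0$ with $|\phi_\varepsilon(-L_\varepsilon)|=r$. Lemma 3.1 gives $L_\varepsilon\to+\infty$, and (3.1) gives
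$$|\Psi_\varepsilon(\xi-L_\varepsilon)|\le Ce^{-(\lambda-2\eta)\xi}\qquad\text{for }0\le\xi\le L_\varepsilon.\tag{3.2}$$

Along a sequence $\varepsilon\to0$, the functions $\phi_\varepsilon(\cdot-L_\varepsilon)$ converge in $C^1_{\rm loc}$ to a bounded minimizing solution $\phi$ with $|\phi(0)|=r$. By (3.2), $\phi$ is a front with steepness at least $\lambda-2\eta$. No eigenvalue lies in $(-\lambda,-\lambda+2\eta]$, so its steepness is at least $\lambda$. This proves conclusion 2. If $c=c_{\rm nl}=c_{\rm lin}$, then $\lambda=c/2$, which completes the proof of conclusion 1.

Under the hypotheses of conclusion 3, take $c=2$. Lemma 2.2 shows that $\phi\in\mathcal F_a$ for some $a\ne0$. Set $W_\varepsilon(\xi)=e^\xi\phi_\varepsilon(\xi-L_\varepsilon)$ and $W=e^\xi\phi$. By (2.1) and (3.2), $|PW_\varepsilon''|\le Ce^{-\alpha\xi/2}$ on $[0,L_\varepsilon]$. Taylor's formula and dominated convergence give
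$$\frac{PW_\varepsilon(L_\varepsilon)}{L_\varepsilon}\longrightarrow PW'(0)+\int_0^\infty PW''\,d\xi=a.$$
The left-hand side is a positive multiple of $\mathfrak u$, and therefore so is $a$. Translating $\phi$ multiplies its amplitude by an arbitrary positive number, and $\mathfrak u$ was arbitrary. Theorem 1 is proved. ∎

## 4 Proof of Theorem 2

In this section and the next, $\mu_1=-1$ and (H$_\alpha$) holds. The $L^2$-norm in space is written $\|\cdot\|$. Constants $C$ are independent of space and time. Their dependence on the solution is discussed at the end of Section 4.6.

### 4.1 A priori bounds

The maximum principle applied to $|u|^2$ gives $|u|\le\max(R_V,\sup|u_0|)$. By parabolic regularity, $u_x$, $u_{xx}$ and $u_t$ are bounded for $t\ge1$. The function $w(y,t)=e^yu(y+2t,t)$ solves
$$w_t=w_{yy}-F(y,w).\tag{4.1}$$
Since $F$ is Lipschitz, Duhamel's formula and Gronwall's lemma show that two solutions issued from a bounded subset of $\mathcal X_k$ satisfy, pointwise,
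$$|w-\tilde w|(\cdot,t)\le e^{Ct}e^{t\partial_y^2}|w-\tilde w|(\cdot,0).\tag{4.2}$$
In particular,
$$|w(y,t)|\le Ce^{Ct}(1+|y|)^{-k}.\tag{4.3}$$

We use the following standard facts about (4.1) in $L^2$ [He, Chapter 3].

- The function $w$ belongs to $C((0,\infty),H^2)\cap C^1((0,\infty),H^1)$.
- One has $\|w(t)\|_{H^1}\le C\|w(t-\frac12)\|$ for $t\ge1$.
- For fixed $t>0$, $w(t)\in H^1$ depends continuously on $u_0\in\mathcal X_k$.

The energy $E(t)=\mathcal H[w(t)]=e^{-4t}\mathcal E_2[u(\cdot,t)]$ satisfies $E'=-\|w_t\|^2$. By Proposition 2.1, it can become negative only if $c_{\rm nl}>2$.

**From now on, assume that (A) fails**, so that $E\ge0$. Then $\int_1^\infty\|w_t\|^2dt\le E(1)$. The Cauchy–Schwarz inequality gives $\|w(t)\|\le C\sqrt t$, and hence
$$\|w(t)\|_{H^1}\le C\sqrt t\qquad\text{for }t\ge1.\tag{4.4}$$

For $t\ge1$, pass to the delayed frame:
$$v(\xi,t)=u(x_*(t)+\xi,t),\qquad W(\xi,t)=e^\xi v(\xi,t)=t^{3/2}w\big(\xi-\tfrac32\ln t,\,t\big).$$
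Then
$$W_t=W_{\xi\xi}-F(\xi,W)+\frac3{2t}(W-W_\xi).\tag{4.5}$$
For $q\in[0,2]$, consider the property
$$|W(\xi,t)|\le Ct^q(1+\xi_+)\quad\text{and}\quad\|W_\xi(t)\|\le Ct^{q+1/4}\qquad\text{for }\xi\in\mathbb R,\ t\ge1.\tag{P$_q$}$$
By (4.4), (P$_2$) holds. The aim is to reach (P$_0$).

### 4.2 Diffusive tails

Fix $\delta\in(0,1/4)$ with $2+2\delta\le k$, and set
$$\|f\|_*=\sup_{y\ge0}(1+y)^{2+2\delta}|f(y)|.$$
Let $S(t)$ be the Dirichlet heat semigroup on $(0,\infty)$. It multiplies the sine transform $\hat f(\kappa)=\int_0^\infty\sin(\kappa y)f(y)\,dy$ by $e^{-\kappa^2t}$. From $|\sin s|\le s$ and $|\sin s-s|\le2\min(s,s^3)$, we get
$$|\hat f(\kappa)|\le C\kappa\|f\|_*,\qquad\Big|\hat f(\kappa)-\kappa\int_0^\infty yf\,dy\Big|\le C\kappa^{1+2\delta}\|f\|_*.\tag{4.6}$$
Plancherel's identity then gives
$$\|S(t)f\|\le C(1+t)^{-3/4}\|f\|_*,\qquad\|\partial_tS(t)f\|\le Ct^{-7/4}\|f\|_*.\tag{4.7}$$
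Using the second bound if $\tau\le t/2$, and the first otherwise, we obtain
$$\|S(t-\tau)f-S(t)f\|\le C\,\frac\tau t\,(1+t-\tau)^{-3/4}\|f\|_*\qquad\text{for }1\le\tau\le t.\tag{4.8}$$

Given $h:[0,\infty)\to N$ with $\|h\|_*<\infty$, define the *diffusive tail*
$$\Phi(\xi,t)=t^{3/2}\big(S(t)h\big)(\xi)\ \text{ for }\xi>0,\qquad\Phi(\xi,t)=0\ \text{ for }\xi\le0,$$
and the vectors
$$A(t)=\Phi_\xi(0^+,t),\qquad a=\frac1{2\sqrt\pi}\int_0^\infty yh\,dy\in N.$$
Second derivatives in $\xi$ are always taken pointwise, away from $\xi=0$. With this convention,
$$\Phi_t=\Phi_{\xi\xi}+\frac3{2t}\Phi.$$

**Lemma 4.1 (bounds on the tail).** *For $t\ge1$, with constants proportional to $\|h\|_*$,*
$$|\Phi_\xi|\le C,\qquad|\Phi_{\xi\xi}|\le Ct^{-1/2},\qquad\|\Phi_\xi\|\le Ct^{1/4},$$
$$|A'(t)|\le Ct^{-1-\delta},\qquad|\Phi_t|\le Ct^{-1-\delta}(1+\xi_+)^3.$$
*Moreover, $\Phi(\xi,t)\to a\xi_+$ locally uniformly as $t\to+\infty$.*

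*Proof.* For $\xi>0$,
$$\Phi=\frac2\pi\,t^{3/2}\int_0^\infty e^{-\kappa^2t}\sin(\kappa\xi)\,\hat h(\kappa)\,d\kappa.$$
The first three bounds follow from the first inequality of (4.6). By the second inequality, $\Phi=a\xi e^{-\xi^2/4t}+\Phi^{\rm r}$, where
$$\Phi^{\rm r}(0,t)=0,\qquad|\Phi^{\rm r}_\xi|\le Ct^{-\delta},\qquad|\Phi^{\rm r}_{\xi t}|\le Ct^{-1-\delta}.$$
The explicit term has slope $a$ at $\xi=0$, and its time derivative is $O(\xi^3t^{-2})$. The remaining claims follow. ∎

### 4.3 Approximation of the leading edge

Fix a smooth function $\theta:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define the moment
$$m(t)=\int_0^\infty y\,\theta(y)\,Pw(y,t)\,dy.$$

**Lemma 4.2 (distance to a diffusive tail).** *Assume* (P$_q$). *There is $h$ with $\|h\|_*\le C$ such that $Z=W-\Phi$ satisfies*
$$\|Z(t)\|\le Ct^{q+3/8}\qquad\text{for }t\ge1.$$
*If $q=0$, then in addition $|m(t)-2\sqrt\pi\,a|\le C_\gamma t^{-\gamma}$ for every $\gamma<1/2$.*

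*Proof.* The function $z=\theta w$ vanishes at $y=0$ and solves
$$z_t=z_{yy}-Mz+f,\qquad f=-2\theta'w_y-\theta''w-\theta e^yg(e^{-y}w).$$
Choose $\varepsilon\in(0,1/8]$ such that $s=3/2-q-\varepsilon$ differs from $1$. By (P$_q$),
$$|w(y,t)|\le Ct^{q-3/2}(1+\ln t)(1+y_+).$$
The interior gradient estimate for (4.1) gives the same bound for $w_y$ on $0\le y\le1$; for $t$ near $1$, use also (4.3). Applying (2.1) with $\eta=\min(\alpha,\varepsilon)$, and recalling that $q\le2$, we find
$$\|f(t)\|_*\le Ct^{-s}.$$
Also $\|z(1)\|_*\le C$, by (4.3). Duhamel's formula reads
$$z(t)=e^{-(t-1)M}S(t-1)z(1)+\int_1^te^{-(t-\tau)M}S(t-\tau)f(\tau)\,d\tau.$$
We claim that, for a suitable $h$,
$$\|z(t)-S(t)h\|\le Ct^{1/4-s}.\tag{4.9}$$

If $s<1$, take $h=0$. Then (4.9) follows from (4.7) and the bound $\int_1^t(1+t-\tau)^{-3/4}\tau^{-s}d\tau\le Ct^{1/4-s}$.

If $1<s<3/2$, take $h=Pz(1)+\int_1^\infty Pf(\tau)\,d\tau$. Since $M$ is positive definite on $N^\perp$, we have $\|(I-P)z(t)\|\le Ct^{-s}$. By (4.7) and (4.8),
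$$\|Pz(t)-S(t)h\|\le Ct^{-7/4}+\frac Ct\int_1^t\frac{\tau^{1-s}\,d\tau}{(1+t-\tau)^{3/4}}+Ct^{-3/4}\int_t^\infty\tau^{-s}d\tau.$$
Each term is at most $Ct^{1/4-s}$, so (4.9) holds again.

Now extend $S(t)h$ by zero to $y<0$, and write $b=\frac32\ln t$. Then
$$Z(\xi)=t^{3/2}\big[(1-\theta)w\big](\xi-b)+t^{3/2}\big[z-S(t)h\big](\xi-b)+\big[\Phi(\xi-b)-\Phi(\xi)\big].$$
The $L^2$-norms of the three terms are bounded as follows.

- The first is at most $Ct^q(1+\ln t)^{3/2}$, by (P$_q$) and $|W|\le Ce^\xi$.
- The second is at most $Ct^{q+1/4+\varepsilon}$, by (4.9).
- The third is at most $b\|\Phi_\xi\|\le Ct^{1/4}\ln t$.

This proves the bound on $Z$.

If $q=0$, we are in the case $s>1$, and $h$ does not depend on $\varepsilon$. Since $S(t)$ preserves first moments,
$$2\sqrt\pi\,a-m(t)=\int_t^\infty\!\!\int_0^\infty yPf\,dy\,d\tau=O(t^{-1/2+\varepsilon}),$$
and $\varepsilon$ may be taken arbitrarily small. ∎

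### 4.4 Energy relative to the tail

In Sections 4.4 to 4.6, property (P$_q$) is assumed, and $\Phi$ and $Z$ are given by Lemma 4.2. Define the *relative energy*
$$G(t)=\int_{\mathbb R}\Big(\tfrac12|Z_\xi|^2+e^{2\xi}U(v)\Big)\,d\xi-A(t)\cdot W(0,t)$$
and the *dissipation*
$$D(t)=\|Y(t)\|^2,\qquad\text{where }Y=Z_{\xi\xi}-F(\xi,W).$$
The last term of $G$ is bounded, because $W(0,t)=v(0,t)$. Also $|G(1)|\le C$.

**Lemma 4.3 (approximate decrease of the relative energy).** *For $t\ge1$,*
$$G'(t)+\tfrac12D(t)\le Ct^{2q-1-\delta}.$$

*Proof.* The function $Z$ is $C^1$ in time with values in $H^1$. By (4.5),
$$Z_t=Y+\frac3{2t}(Z-W_\xi).$$
At $\xi=0$, the derivative $Z_\xi$ jumps by $-A(t)$, and $Z_t=W_t$. Hence
$$\int Z_\xi\cdot Z_{\xi t}\,d\xi=-\int Z_{\xi\xi}\cdot Z_t\,d\xi+A\cdot W_t(0,t).$$
Since $W_t=Z_t+\Phi_t$, it follows that
$$G'=-\int Y\cdot Z_t\,d\xi+\int F\cdot\Phi_t\,d\xi-A'\cdot W(0,t).$$

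By Lemma 4.2 and (P$_q$), the first term is at most
$$-\tfrac12D+Ct^{-2}\big(\|Z\|^2+\|W_\xi\|^2\big)\le-\tfrac12D+Ct^{2q-5/4}.$$
In the second term $MW\cdot\Phi_t=0$, because $\Phi_t$ takes values in $N$. By (2.1), (P$_q$) and Lemma 4.1, this term is at most
$$Ct^{-1-\delta}\,t^{(1+\alpha)q}\int_0^\infty e^{-\alpha\xi}(1+\xi)^5d\xi\le Ct^{2q-1-\delta}.$$
The third term is $O(t^{-1-\delta})$. Since $\delta<1/4$, the lemma follows. ∎

The quantity $Y$ measures how far $v$ is from a stationary solution, through the identities
$$v_t+\frac3{2t}v_\xi=v_{\xi\xi}+2v_\xi-\nabla V(v)=e^{-\xi}(Y+\Phi_{\xi\xi}).\tag{4.10}$$

### 4.5 Coercivity up to dissipation

Set
$$K(t)=1+\|Z_\xi(t)\|,\qquad\sigma(t)=\ln K(t)\ge0,$$
$$\widehat W(\xi,t)=e^\xi v(\sigma(t)+\xi,t)=\frac{W(\sigma(t)+\xi,t)}{K(t)}.$$
By (4.4) and Lemma 4.1,
$$K(t)\le Ct^2.\tag{4.11}$$

Since $v$ is bounded, $|\widehat W|\le Ce^\xi$. Since $W=Z+\Phi$, the derivative $\widehat W_\xi$ is the sum of a function of $L^2$-norm at most $1$ and a function bounded by $C/K$. Therefore
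$$|\widehat W(\xi,t)|\le C\min(e^\xi,1+\xi_+).\tag{4.12}$$
By (2.2) and $M\ge0$,
$$\frac G{K^2}\ge\frac12\Big(1-\frac1K\Big)^2-\frac C{K^2}-C\int_{\mathbb R}e^{-\alpha\xi}|\widehat W|^{2+\alpha}d\xi.\tag{4.13}$$
By (4.12), the integrand has an integrable bound independent of $t$. In particular,
$$G\ge-CK^2.\tag{4.14}$$

**Lemma 4.4 (coercivity up to dissipation).** *If (C) fails, then for $t\ge1$,*
$$K(t)^2\le C\Big(1+G(t)_++\int_t^{t+1}D\,d\tau\Big).$$

*Proof.* Otherwise there are times $t_n$ such that $K_n=K(t_n)\to\infty$ and
$$G(t_n)_++\int_{t_n}^{t_n+1}D\,d\tau=o(K_n^2).\tag{4.15}$$
By (4.11), $t_n\to\infty$ and $\sigma_n=\sigma(t_n)=O(\ln t_n)$.

The functions $v_n(\xi,\tau)=v(\sigma_n+\xi,t_n+\tau)$ are bounded in $C^1(\mathbb R\times[0,1])$, so a subsequence converges locally uniformly. They satisfy (4.10) with the right-hand side
$$K_n^{-1}e^{-\xi}(Y+\Phi_{\xi\xi})(\sigma_n+\xi,t_n+\tau),$$
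which tends to zero in $L^2_{\rm loc}$ by (4.15). The limit is therefore independent of $\tau$, and it is a bounded solution $\phi$ of (1.2) with $c=2$.

By (4.12), $v_n(\cdot,0)\to\phi$ on half-lines, and $|e^\xi\phi|\le C(1+\xi_+)$. The decomposition of $\widehat W_\xi$ used for (4.12), together with $K_n\to\infty$, shows that $(e^\xi\phi)'\in L^2$. By Lemma 2.2, $\phi$ is zero or a borderline front. The second possibility is (C), with $x_n=x_*(t_n)+\sigma_n$. Hence $\phi=0$.

By dominated convergence, the integral in (4.13) then tends to zero at the times $t_n$. Thus $\liminf G(t_n)/K_n^2\ge1/2$, which contradicts (4.15). ∎

### 4.6 Lowering the exponent

**Lemma 4.5 (bootstrap).** *Assume* (P$_q$) *and that (C) fails. Let $q'=\max(q-\delta/4,0)$. Then*
$$|G(t)|+K(t)^2\le Ct^{2q'}\qquad\text{for }t\ge1,$$
*and* (P$_{q'}$) *holds.*

*Proof.* Write $B(t)=t^{2q'}$. Since $2q-\delta<2q'$ and $q'\ge0$,
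$$\int_1^{t+1}\tau^{2q-1-\delta}d\tau\le CB(t).$$
Lemma 4.3 therefore gives
$$G(t)\le CB(t),\qquad G(t+1)+\frac12\int_t^{t+1}D\,d\tau\le G(t)+CB(t).\tag{4.16}$$

We next bound $G$ from below. By (4.14), Lemma 4.4 and the first inequality of (4.16),
$$-G(t)\le C\Big(B(t)+\int_t^{t+1}D\,d\tau\Big).$$
Combined with the second inequality of (4.16), this provides constants $\nu,C_1>0$ such that
$$-G(t+1)\ge(1+2\nu)\big(-G(t)\big)-C_1B(t).$$

Choose $T$ such that $B(t+1)\le(1+\nu)B(t)$ for $t\ge T$. Suppose that $-G(t)>C_1B(t)/\nu$ for some $t\ge T$. Then
$$-G(t+1)\ge(1+\nu)\big(-G(t)\big)>C_1B(t+1)/\nu.$$
By induction, $-G(t+n)$ grows exponentially in $n$. This is impossible, since $-G\le Ct^4$ by (4.11) and (4.14). Hence $-G\le CB$ for $t\ge T$, and the bound $-G\le Ct^4$ covers $1\le t\le T$.

Thus $|G|\le CB$. Now (4.16) gives $\int_t^{t+1}D\,d\tau\le CB(t)$, and Lemma 4.4 gives $K^2\le CB$.

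Finally, (4.12) and $\sigma\ge0$ yield $|W|\le CK(1+\xi_+)$, while $\|W_\xi\|\le K+Ct^{1/4}$. This is (P$_{q'}$). ∎

If (C) fails, finitely many applications of Lemma 4.5 lead from (P$_2$) to (P$_0$).

**Remark 4.6 (uniformity).** Apart from the constant of Lemma 4.4, every constant above depends on the solution only through earlier constants and an upper bound for $\|u_0\|_{\mathcal X_k}$. If $V$ has no borderline front, the proof of Lemma 4.4 applies unchanged when the solution depends on $n$. In that case all constants are uniform over the initial conditions in a bounded subset of $\mathcal X_k$ for which (A) fails.

### 4.7 Identification of the limit profiles

Assume that (A) and (C) fail, and apply Lemmas 4.2, 4.3 and 4.5 with $q=0$. Then $G$ and $K$ are bounded, and the error term in Lemma 4.3 is integrable. Consequently
$$\int_1^\infty D\,dt<\infty.$$
By (P$_0$), $|v(\xi,t)|\le C(1+\xi)e^{-\xi}$ for $\xi\ge0$. Together with the bounds on the derivatives of $v$, this makes $t\mapsto v(\cdot,t)$ a continuous and relatively compact curve for convergence on half-lines. Its set of limit points is nonempty and connected.

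Let $v(\cdot,t_n)\to\phi$, with $t_n\to\infty$. The right-hand side of (4.10), translated in time by $t_n$, tends to zero in $L^2_{\rm loc}(\mathbb R\times[0,1])$. As in Lemma 4.4, $\phi$ is a bounded solution of (1.2) with $c=2$.

By Lemma 4.1, $Z(\cdot,t_n)\to e^\xi\phi-a\xi_+$ locally uniformly. Since $\|Z_\xi\|$ is bounded,
$$(e^\xi\phi)'-a\in L^2(0,\infty).$$
The vector $a$ of the diffusive tail is therefore the vector $a$ that Lemma 2.2 associates with $\phi$.

- If $a\ne0$, every limit point belongs to $\mathcal F_a$, and (B) holds.
- If $a=0$, every limit point is zero or a borderline front. A borderline front would give (C) with $x_n=x_*(t_n)$. Hence (D) holds.

It remains to check that the cases are exclusive. Clearly (B) and (D) exclude each other. If either holds, $t_n\to\infty$ and $x_n\ge x_*(t_n)$, then every limit of $u(x_n+\cdot,t_n)$ is zero or a translate of an element of $\mathcal F_a$. So (C) fails. Theorem 2 is proved. ∎

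## 5 Proof of Theorem 3

### 5.1 Effect of a remote perturbation

Since $k<5/2$, we can fix $\gamma\in(0,1/2)$, $\rho\in(0,1)$ and $\beta$ such that
$$k<\beta<2+\rho\gamma.$$
The moment $m(t)$ is defined for every $u_0\in\mathcal X_k$, and by (4.2) it depends continuously on $u_0$. The sets
$$\mathcal Z_n=\{u_0\in\mathcal X_k:\ |m(t)|\le nt^{-\gamma}\text{ for all }t\ge1\}$$
are therefore closed. By Section 4.7 and Lemma 4.2, $\mathcal Z\subset\bigcup_n\mathcal Z_n$.

Fix a unit vector $\mathfrak u\in N$ and a function $\psi\in C_c^\infty((1,2))$ with $\int y\psi\,dy=1$. For $\ell\ge1$, set
$$u_0^\ell(x)=u_0(x)+\ell^{-\beta}e^{-x}\psi(x/\ell)\,\mathfrak u.$$
Then $\|u_0^\ell-u_0\|_{\mathcal X_k}\le C\ell^{k-\beta}$, which tends to $0$ as $\ell\to\infty$.

**Lemma 5.1 (leaving $\mathcal Z_n$).** *If $u_0\in\mathcal Z_n$, then $u_0^\ell\notin\mathcal Z_n$ for all large $\ell$.*

*Proof.* Let $w^\ell$ and $m^\ell$ correspond to $u_0^\ell$. Then $m^\ell(0)-m(0)=\ell^{2-\beta}\mathfrak u$. Testing (4.1) against $y\theta$, which (4.3) justifies, gives
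$$m'(t)=\int_0^\infty\Big((y\theta)''Pw-y\theta\,e^yPg(e^{-y}w)\Big)\,dy,$$
and likewise for $m^\ell$.

Let $0<t\le T=\ell^\rho$, with $\ell$ large. For $y\le\ell/2$, inequality (4.2) gives
$$|w^\ell-w|\le Ce^{CT-\ell^2/(16T)}\le e^{-\ell}.$$
For $y\ge\ell/2$, the factor $(y\theta)''$ vanishes. There, by (2.1) and (4.3), the nonlinear terms of both solutions are at most $Ce^{CT-\alpha y}$. Since $T=o(\ell)$, it follows that $|(m^\ell-m)'|\le Ce^{-\alpha\ell/4}$ on $(0,T]$. Hence
$$|m^\ell(T)-m(T)|\sim\ell^{2-\beta}\qquad\text{as }\ell\to\infty.$$
If both initial conditions were in $\mathcal Z_n$, this quantity would be at most $2n\ell^{-\rho\gamma}=o(\ell^{2-\beta})$. ∎

### 5.2 Conclusion

By Lemma 5.1, each closed set $\mathcal Z_n$ has empty interior. Thus $\mathcal Z$ is meagre.

Suppose now that there is no borderline front, and let $\mathcal B$ be a closed ball of $\mathcal X_k$. When (A) fails, (D) is equivalent to $a=0$, hence to $m(t)\to0$. By Lemma 4.2 and Remark 4.6, there is a single $n$ such that
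$$\mathcal Z\cap\mathcal B=\mathcal Z_n\cap\mathcal B\cap\{u_0:\ E(t)\ge0\text{ for all }t>0\}.$$
The right-hand side is closed, so $\mathcal Z$ is closed. If $u_0\in\mathcal Z$, take $\mathcal B$ centred at $u_0$. Lemma 5.1 then shows that $u_0^\ell\notin\mathcal Z$ for large $\ell$. Theorem 3 is proved. ∎

*Proof of Corollary 1.3.* Compactly supported perturbations preserve steepness. By Theorem 3, the steep initial conditions outside $\mathcal Z$ form an open dense subset of all steep initial conditions. By Theorem 2, each of them is of type (A) or (B).

In case (A), choose $t>0$ with $\mathcal E_2[u(\cdot,t)]<0$. By (4.2) and parabolic smoothing, $u(\cdot,t)$ belongs to every $H^1_c$. The function $c\mapsto\mathcal E_c[u(\cdot,t)]$ is continuous, hence negative at some $c_0>2$. The last assertion of Proposition 2.1 applies. ∎

## References

- [AK] N. Alikakos, N. Katzourakis, *Heteroclinic travelling waves of gradient diffusion systems*, Trans. Amer. Math. Soc. 363 (2011).
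- [Av] M. Avery, *Front selection in reaction-diffusion systems via diffusive normal forms*, arXiv:2211.11829.
- [AHS] M. Avery, M. Holzer, A. Scheel, *Selection mechanisms in front invasion*, arXiv:2512.07764.
- [AS] M. Avery, A. Scheel, *Universal selection of pulled fronts*, Comm. Amer. Math. Soc. 2 (2022).
- [Br] M. Bramson, *Convergence of solutions of the Kolmogorov equation to travelling waves*, Mem. Amer. Math. Soc. 44 (1983).
- [CL] X. Chen, Z. Liang, *Existence of traveling waves for vector valued gradient flows*, arXiv:2506.06647.
- [EvS] U. Ebert, W. van Saarloos, *Front propagation into unstable states: universal algebraic convergence towards uniformly translating pulled fronts*, Physica D 146 (2000).
- [FM] P. Fife, J. B. McLeod, *The approach of solutions of nonlinear diffusion equations to travelling front solutions*, Arch. Ration. Mech. Anal. 65 (1977).
- [GJ] Th. Gallay, R. Joly, *Global stability of travelling fronts for a damped wave equation with bistable nonlinearity*, Ann. Sci. Éc. Norm. Supér. 42 (2009).
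- [Gi] T. Giletti, *Monostable pulled fronts and logarithmic drifts*, arXiv:2105.12611.
- [HNRR] F. Hamel, J. Nolen, J.-M. Roquejoffre, L. Ryzhik, *A short proof of the logarithmic Bramson correction in Fisher-KPP equations*, Netw. Heterog. Media 8 (2013).
- [Ha] P. Hartman, *Ordinary Differential Equations*, Wiley, 1964.
- [He] D. Henry, *Geometric Theory of Semilinear Parabolic Equations*, Lecture Notes in Math. 840, Springer, 1981.
- [LMN] M. Lucia, C. Muratov, M. Novaga, *Existence of traveling waves of invasion for Ginzburg–Landau-type problems in infinite cylinders*, Arch. Ration. Mech. Anal. 188 (2008).
- [Mu] C. Muratov, *A global variational structure and propagation of disturbances in reaction-diffusion systems of gradient type*, Discrete Contin. Dyn. Syst. B 4 (2004).
- [NRR] J. Nolen, J.-M. Roquejoffre, L. Ryzhik, *Convergence to a single wave in the Fisher-KPP equation*, Chin. Ann. Math. B 38 (2017).
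- [OR1] R. Oliver-Bonafoux, E. Risler, *Global convergence towards pushed travelling fronts for parabolic gradient systems*, arXiv:2306.04413.
- [OR2] R. Oliver-Bonafoux, E. Risler, *Existence of a pulled or pushed travelling front invading a critical point for parabolic gradient systems*, arXiv:2312.10427.
- [Ri] E. Risler, *Global convergence toward traveling fronts in nonlinear parabolic systems with a gradient structure*, Ann. Inst. H. Poincaré Anal. Non Linéaire 25 (2008).
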